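# Stationary Distributions and Entrywise Directed Laplacian Solving in Nearly-Linear Time, with No Condition Number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the stationary distribution of any irreducible Markov chain, with small relative error in every coordinate, in nearly-linear time. The running time counts bit operations, allows floating-point input, and does not depend on the mixing time or on any condition number. The same bound holds for solving row or column diagonally dominant M-matrix systems with nonnegative right-hand side. The symmetric special case resolves both open problems of Farfan, Ghadiri and Yang.

## 1. Introduction

Write $x\approx_\varepsilon y$ if $e^{-\varepsilon}y\le x\le e^{\varepsilon}y$ in every coordinate. A matrix is *RDDL* if its off-diagonal entries are nonpositive and its row sums are nonnegative. An invertible symmetric RDDL matrix is *SDDM*. A *$B$-bit float* is a number $a2^c$, where $a$ and $c$ are $B$-bit integers. As in [GNY], a floating-point RDDL matrix is specified by its off-diagonal entries and its row sums.

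**Theorem 1.** Let $\varepsilon,\delta\in(0,1/10)$, and let all input numbers be $B$-bit floats. A randomized algorithm performs each of the following tasks with probability at least $1-\delta$, using
$$m\,B\,\log^{O(1)}\!\big(n/(\varepsilon\delta)\big)$$
bit operations.

1. Given an irreducible Markov chain with $n$ states and $m$ nonzero transition rates or probabilities, compute $\tilde\pi\approx_\varepsilon\pi$, where $\pi$ is the stationary distribution.
2. Given an invertible $n\times n$ RDDL matrix $L$ with $m$ nonzero entries and a vector $b\ge0$, compute $\tilde x\approx_\varepsilon L^{-1}b$ and $\tilde y\approx_\varepsilon L^{-\top}b$.

In particular, in any weighted digraph, the hitting times and escape probabilities for given targets can be approximated from all starting vertices in nearly-linear time. An entrywise approximation of all of $L^{-1}$ takes $\tilde O(mnB)$ time.

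### Previous results

The best previous entrywise bounds known to us are below. Here $\kappa$ is the condition number, and factors depending on the accuracy and the input word length are omitted.

| Matrices | Input | Bit operations | Source |
|---|---|---|---|
| SDDM | integer | $\tilde O(m\sqrt n)$ | [GNY] |
| SDDM | integer | $m\,2^{O(\sqrt{\log n})}$ | [FGY] |
| RDDL | integer | $mn^{1+o(1)}\log^{O(1)}\kappa$ | [GNY] |
| general | integer | matrix multiplication time | [Sto] |
| RDDL | float | $\tilde O(n^3)$ | [GTH, OC, GNY] |
| **RDDL** | **float** | $\tilde O(m)$ | **Theorem 1** |

Farfan, Ghadiri and Yang [FGY] ask, for SDDM matrices, whether $m\,\mathrm{polylog}\,n$ time is possible and whether floating-point input can be handled.

The fast directed Laplacian solvers [CKP16, CKP17, CKK18, AJSS] give only normwise guarantees. Their running times are polylogarithmic in the condition number or the mixing time, and both can be $2^{\Omega(n)}$ even in unweighted digraphs. So Theorem 1(1) is new even for error in total variation. Kelner's recent $\tilde O(mn\log(\kappa/\varepsilon))$ solver for general matrices [Kel] is also normwise and also depends on $\kappa$.

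The exponent of our polylogarithm is large, and we have not tried to reduce it.

### Outline and sources of ideas

**Compressed random walks (§3–4).** We repeatedly splice random pairs of consecutive edges in an Eulerian flow. This produces a nearly-linear-size representation of a few long walks from every vertex. We prove that these walks estimate the probability of hitting any fixed set, from every start. The same process gives a normwise solver in finite precision, so no external solver is needed. The process builds on randomized elimination [KS, CKK18] and on the path-length weights of [DGGP]. Our use of entropy is in the spirit of [BDKY].

**A Dijkstra-like sweep (§5).** We find the coordinates of the solution from large to small, as in the threshold decay of [GNY, FGY]. Hitting estimates predict which coordinates come next. They replace the low-diameter covers of [FGY] and need no symmetry. This step still depends polylogarithmically on the lifetime of the walk.

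**Contraction (§6).** We remove that dependence by $O(\log^2n)$ rounds of contracting the regions in which the chain gets trapped. This is modelled on the reduction of minimum arborescence to shortest paths [Lov, FO].

## 2. Preliminaries

We use two known results. The first is immediate from the Markov chain tree theorem, which says that $\pi_v$ is proportional to the sum, over spanning trees directed towards $v$, of the product of their rates (compare [OC]).

**Fact A.** If two irreducible chains on at most $n$ states have off-diagonal rates $w\approx_a w'$, then their stationary measures can be scaled so that $\pi\approx_{na}\pi'$.

**Fact B** (Freedman's inequality [Tro]). Let $Z_k$ be $n\times n$ martingale differences with $\|Z_k\|\le\rho$. Suppose that $\sum_k\mathbb E_{k-1}Z_kZ_k^\top$ and $\sum_k\mathbb E_{k-1}Z_k^\top Z_k$ always have norm at most $\sigma^2$. Then the probability that some partial sum has norm at least $t$ is at most $2n\exp\!\big(-\frac{t^2/2}{\sigma^2+\rho t/3}\big)$.

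A substochastic matrix $P$ defines a killed random walk with Green matrix $G=(I-P)^{-1}$. Its *lifetime* is $\|G\|_\infty$. Decreasing entries of $P$, or passing to a principal submatrix, does not increase the lifetime. Let $\mathrm{hit}(u,A)$ be the probability that the walk from $u$ visits $A$, time $0$ included. Then $G_{uv}=\mathrm{hit}(u,\{v\})\,G_{vv}\le G_{vv}$.

We write $\|x\|_U=\sqrt{x^\top Ux}$.

### Networks

A *network* is a directed multigraph on $V\cup\{0\}$, loops allowed, with weights $f_e>0$. Each $z\in V$ has in-weight equal to its out-weight, denoted $d_z>0$. Vertex $0$ is the *root*. Edge $e$ goes from $e^-$ to $e^+$. The random walk on a network chooses out-edges in proportion to weight and stops at the root.

Some edges may be *marked*. Put $s_e=0$ if $e$ is marked and $s_e=1$ otherwise. Let $\chi_v\in\mathbb R^V$ be the unit vectors, with $\chi_0=0$. Define
$$D=\operatorname{diag}(d),\qquad M=D-\sum_ef_es_e\chi_{e^-}\chi_{e^+}^\top,\qquad U=\tfrac12(M+M^\top),$$
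$$\alpha_e=\chi_{e^+}-s_e\chi_{e^-},\qquad \beta_e=\chi_{e^-}-s_e\chi_{e^+}.$$
Then
$$M\chi_z=\sum_{e^+=z}f_e\alpha_e,\qquad M^\top\chi_z=\sum_{e^-=z}f_e\beta_e.\tag{1}$$
With the convention $x_0=0$, balance gives
$$2x^\top Ux=\sum_{e\text{ unmarked}}f_e(x_{e^-}-x_{e^+})^2+\sum_{e\text{ marked}}f_e(x_{e^-}^2+x_{e^+}^2).\tag{2}$$
So $U$ is the Laplacian of an electrical network grounded at $0$. An unmarked edge is a resistor of resistance $2/f_e$. A marked edge joins each of its endpoints to the ground by such a resistor.

**Lemma 2.**

(a) Each of $\sum f_e\alpha_e\alpha_e^\top$, $\sum f_e\beta_e\beta_e^\top$, $MD^{-1}M^\top$ and $M^\top D^{-1}M$ is $\preceq2U$. Also $U\preceq2D$.

(b) If $U\succ0$, then $M^{-1}$ exists and is nonnegative, and
$$\|M^{-1}y\|_U\le\|y\|_{U^{-1}},\qquad \|M^{-1}\alpha_e\|_\infty\le\|\alpha_e\|_{U^{-1}}^2.$$

*Proof.* (a) The first two bounds and the last follow from (2). The other two then follow from (1) and Cauchy–Schwarz.

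(b) If $Mx=y$, then $\|x\|_U^2=x^\top y\le\|x\|_U\|y\|_{U^{-1}}$. This gives invertibility and the first bound.

Both $M$ and $M^\top$ have the form $D(I-P)$ with $P$ substochastic. Hence $M^{-1}\ge0$, and each diagonal entry of $M^{-1}$ is the largest entry in its row and in its column. This settles the second bound when $\alpha_e$ is $0$ or $\pm\chi_v$.

Otherwise $\alpha_e=\chi_v-\chi_z$ with $v,z\in V$. Then $x=M^{-1}\alpha_e$ has $x_v\ge0\ge x_z$ and is harmonic elsewhere. By the maximum principle, $\|x\|_\infty\le x_v-x_z=\alpha_e^\top x\le\|\alpha_e\|^2_{U^{-1}}$. ∎

## 3. Random splicing

Let $\lambda$ be an integer larger than a suitable absolute constant. In this section the initial network satisfies the following conditions.

- It has $m\le2^\lambda$ edges, its weights are multiples of $2^{-\lambda}$, and $\sum_zd_z\le2^\lambda$.
- For each of the $n$ vertices $u\in V$ there is exactly one edge $0\to u$, and it has weight $\sigma_u\ge1$.

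Set
$$T=4\lambda,\quad \tau=\lambda^{-3},\quad J=T/\tau,\quad \eta=\lambda^{-14},\quad N=16Jm/\eta .$$

### 3.1 The process

Each current edge $e$ represents a walk from $e^-$ to $e^+$ in the initial network. Its *length* is $\ell_e=\min\{2,\sum_a1/f_a\}$. The sum is over the steps $a$ of that walk, with their initial weights.

To *cut $e$ to width $w$*, round $w$ down to a multiple $w'$ of $2^{-20\lambda}$. Then replace $e$ by parallel copies of weight $w'$ and at most one lighter copy, keeping the total weight. If $w\ge2^{-20\lambda}$, this adds at most $2f_e/w$ edges.

To *splice* a pair $(e,e')$ with $e^+=e'^-=z\in V$, let $\omega=\min(f_e,f_{e'})$. Subtract $\omega$ from both weights and delete edges of weight zero. Then add an edge of weight $\omega$ that represents the concatenated walk. If $e=e'$ is a loop, just delete it. A splice lowers $d_z$ by $\omega$, preserves balance, and does not increase the number of edges.

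Each edge has an *in-slot* at its head and an *out-slot* at its tail, except at the root. A *step* picks each slot with probability $1/N$ and otherwise does nothing. If the slot is at $z$, the step then picks a slot of the opposite type at $z$, with probability proportional to weight. It splices the two edges if the first one picked is the lighter, with ties won by the in-slot. Thus
$$\Pr[(e,e')\text{ is spliced}]\cdot\omega=\frac{f_ef_{e'}}{Nd_z}.\tag{3}$$

The process has phases $j=0,\dots,J-1$. Each phase does the following.

1. Cut every edge to width $\eta/(\ell_e+1/d_{e^-}+1/d_{e^+})$, where $1/d_0:=0$.
2. Perform $\tau N$ steps. After each splice, cut the new edge $e$ to width $\eta/\ell_e$.

Abort if there are ever more than $N/2$ edges, or if some $d_z<2^{-18\lambda}$. Until then, all widths exceed $2^{-20\lambda}$.

All weights are exact $O(\lambda)$-bit numbers. A new walk is stored as a node pointing to its two halves. With balanced trees for sampling, the process takes $m\,\mathrm{poly}(\lambda)$ bit operations. Random integers are drawn by rejection sampling with $\lambda^3$ attempts; its failure probability is absorbed in the bounds below.

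Let $d_z^{(j)}$ be the value of $d_z$ at the start of phase $j$. A spliced edge is no heavier than either parent, and length is subadditive. So before every step of phase $j$,
$$f_e\ell_e\le\eta,\qquad f_e\le\eta\, d_z^{(j)}\ \text{ for each endpoint }z\in V\text{ of }e,\qquad\sum_ef_e\ell_e\le m.\tag{4}$$

### 3.2 Spectral analysis

Fix $A\subseteq V$, and mark the edges whose walk contains a step into a vertex of $A$. *The process does not depend on $A$.*

The concatenation of $e$ and $e'$ has $s=s_es_{e'}$, so a splice changes $M$ by $-\omega\alpha_e\beta_{e'}^\top$. This also holds when $e=e'$, because $(1-s_e)^2=1-s_e$. Cutting does not change $M$. By (1) and (3), one step has conditional means
$$\mathbb E\,\Delta M=-MD^{-1}M/N,\qquad \mathbb E\,\Delta D=-D/N.\tag{5}$$

Let $M_j,U_j,D_j$ be the matrices after $j$ phases. The edges $0\to u$ give $U_0\succeq I/2$. Put $\|Z\|_j=\|U_j^{-1/2}ZU_j^{-1/2}\|$ and
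$$X_j=I-\tau D_j^{-1}M_j,\qquad Y_j=I-\tau M_jD_j^{-1},\qquad E_j=M_{j+1}-M_jX_j .$$
Note that $M_jX_j=Y_jM_j$. For a suitable absolute constant $C_0$, call phase $j$ *good* if both of the following hold.

- **(G1)** Throughout the phase, $(1-2\tau)D_j\preceq D\preceq D_j$ and $\|M-M_j\|_j\le4\tau$.
- **(G2)** $D_{j+1}\preceq(1-\tau/2)D_j$ and $\|E_j\|_j\le C_0\tau^2$.

Condition (G1) implies $(1-4\tau)U_j\preceq U\preceq(1+4\tau)U_j$.

**Lemma 3.** Suppose phases $0,\dots,j-1$ are good. For all $i<j$ and all $x$,
$$\|X_ix\|_{U_i}\le(1+O(\tau^2))\|x\|_{U_{i+1}},\qquad \|Y_ix\|_{U_{i+1}^{-1}}\le(1+O(\tau^2))\|x\|_{U_i^{-1}},\tag{6}$$
$$\|x\|_{U_j^{-1}}\le2\|x\|_{U_0^{-1}}+4T\|x\|_{D_j^{-1}}.\tag{7}$$
Moreover, before each step of phase $j$, every edge satisfies
$$f_e\|\alpha_e\|^2_{U_j^{-1}}=O(\tau^4),\qquad f_e\|\beta_e\|^2_{U_j^{-1}}=O(\tau^4).\tag{8}$$

*Proof.* Let $y=X_ix$ and $w=D_i^{-1}M_ix$, so that $x=y+\tau w$. Since $U_i\preceq2D_i$,
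$$w^\top M_iy=w^\top D_iw-\tau w^\top U_iw\ge0.$$
Hence
$$\|y\|_{U_i}^2\le x^\top M_iy=x^\top(M_{i+1}-E_i)x\le(1+O(\tau^2))\|x\|^2_{U_{i+1}}.$$
The same argument for the transposed matrices bounds $Y_i^\top$. Duality then gives the second half of (6).

Write $x=Y_ix+\tau M_iD_i^{-1}x$. By (6) and Lemma 2(a),
$$\|x\|_{U_{i+1}^{-1}}\le(1+O(\tau^2))\|x\|_{U_i^{-1}}+2\tau\|x\|_{D_i^{-1}}.$$
We have $(1+O(\tau^2))^J\le2$, and $D_i$ decreases with $i$. Iterating gives (7).

Next, $\|\alpha_e\|^2_{U_0^{-1}}$ is an effective resistance in the initial network, and we claim it is at most $2\ell_e$. It is at most $4$ because $U_0\succeq I/2$. If $e$ is unmarked, its walk is a chain of resistors from $e^-$ to $e^+$. If $e$ is marked, the part of its walk from the last marked step onward gives a chain from the ground to $e^+$. This proves the claim. The same holds for $\beta_e$, using the first marked step. Now (4) and (7) bound both quantities in (8) by $O(T^2\eta)=O(\tau^4)$. ∎

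**Lemma 4.** For each fixed $A$, with probability $1-e^{-\Omega(\lambda^3)}$ the process does not abort and all phases are good.

*Proof.* Stop all martingales below at the first abort or the first violation of (G1) or (G2).

*Number of edges.* By (4), the cutting at the start of a phase adds at most $2(m+2n)/\eta\le6m/\eta$ edges. A step adds at most $2\omega(\ell_e+\ell_{e'})/\eta\le4$ edges. By (3) and (4), this quantity has conditional mean at most $4m/(\eta N)$. By Fact B, the $TN$ steps add at most $8Tm/\eta$ edges, except with probability $e^{-\Omega(\lambda^3)}$. The total is then below $8Jm/\eta=N/2$.

*Degrees.* In phase $j$, a step lowers $d_z/d_z^{(j)}$ by at most $\eta$. The conditional mean of the decrease lies between $(1-2\tau)/N$ and $1/N$. So the total conditional variance is at most $\eta\tau$. By Fact B, the martingale part stays below $\tau^2$, except with probability $e^{-\Omega(\lambda^3)}$. This gives both conditions on $D$. It also gives $d_z\ge(1-2\tau)^J>2^{-18\lambda}$.

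*The matrix.* Let $Z=U_j^{-1/2}\,\Delta M\,U_j^{-1/2}$ be the normalized change in one step. By (8), $\|Z\|=O(\tau^4)$. By (3), (8) and Lemma 2(a),
$$\mathbb E\,ZZ^\top\preceq\frac{O(\tau^4)}N\,U_j^{-1/2}\Big(\sum_ef_e\alpha_e\alpha_e^\top\Big)U_j^{-1/2}\preceq\frac{O(\tau^4)}N\,I.$$
The same bound holds for $\mathbb E\,Z^\top Z$. The variance over the phase is therefore $O(\tau^5)$. By Fact B, the martingale part of $M-M_j$ stays below $\tau^2$ in $\|\cdot\|_j$, except with probability $2ne^{-\Omega(1/\tau)}$.

By Lemma 2(a), $\|MD^{-1}M\|_j\le2\|U\|_j\le3$. So the drift (5) sums to at most $3\tau$, and (G1) is not violated. For (G2), factor the normalized drift matrix as
$$\big(U_j^{-1/2}MD_j^{-1/2}\big)\,\big(D_jD^{-1}\big)\,\big(D_j^{-1/2}MU_j^{-1/2}\big).$$
Each factor has norm $O(1)$. By (G1) and $U_j\preceq2D_j$, each stays within $O(\tau)$ of its value at the start of the phase. Hence the total drift is $-\tau M_jD_j^{-1}M_j$ up to an error $O(\tau^2)$ in $\|\cdot\|_j$, with an absolute constant. This proves (G2).

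A union bound over phases and vertices finishes the proof. ∎

When all phases are good, $\sum_zd_z^{(J)}\le2^\lambda e^{-T/2}\le2^{-\lambda}$.

### 3.3 Hitting probabilities are preserved

Let $\mathcal S_u$ be the set of current edges whose walk begins with $0\to u$. Their total weight is always $\sigma_u$. Let $\mathrm{est}(u,A)$ be the fraction of this weight that, at the end of the process, lies on walks visiting $A$. Below, $\mathrm{hit}$ refers to the random walk on the initial network.

**Lemma 5.** For each fixed $A$, with probability $1-e^{-\Omega(\lambda^3)}$,
$$|\mathrm{est}(u,A)-\mathrm{hit}(u,A)|\le0.05\quad\text{for all }u\in V.$$

*Proof.* Fix $u$, and stop the process as in Lemma 4. For the current network, define
$$\nu=\frac1{\sigma_u}\sum_{e\in\mathcal S_u}f_es_e\chi_{e^+},\qquad c=\sum_{e^+=0}f_es_e\chi_{e^-},\qquad c_0=\frac1{\sigma_u}\sum_{e\in\mathcal S_u,\ e^+=0}f_es_e,$$
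$$h=M^{-1}c,\qquad g=M^{-\top}\nu\ge0,\qquad\Phi=c_0+\nu^\top h .$$
Here $h_z\in[0,1]$ is the probability that the random walk from $z$ reaches the root without using a marked edge. The number $\Phi$ is the same probability for a walk that starts with a random edge of $\mathcal S_u$.

Initially $\Phi=1-\mathrm{hit}(u,A)$. At the end, all but $2^{-\lambda}$ of the weight of $\mathcal S_u$ goes directly to the root, so $\Phi$ is within $2^{-\lambda}$ of $1-\mathrm{est}(u,A)$. It remains to show that $\Phi$ moves little.

Put $h_0=1$ and $h_e=s_eh_{e^+}$. Put $g_e=s_eg_{e^-}$ if $e^-\in V$, put $g_e=s_e/\sigma_u$ if $e\in\mathcal S_u$, and put $g_e=0$ otherwise. The equations defining $g$ and $h$ become
$$d_zg_z=\sum_{e^+=z}f_eg_e,\qquad d_zh_z=\sum_{e^-=z}f_eh_e.\tag{9}$$

**One splice.** Consider
$$\hat M=\begin{pmatrix}M&-c\\-\nu^\top&-c_0\end{pmatrix},\qquad \hat g=(g,1),\qquad \hat h=(h,1).$$
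Both $\hat M\hat h$ and $\hat M^\top\hat g$ equal $(0,-\Phi)$. Splicing $(e,e')$ at $z$ changes $\hat M$ by $-\omega\hat\alpha\hat\beta^\top$, where
$$\hat\alpha=\big(\alpha_e,\,-s_e\mathbf 1[e\in\mathcal S_u]/\sigma_u\big),\qquad \hat\beta=\big(\beta_{e'},\,-s_{e'}\mathbf 1[e'^+=0]\big).$$
Therefore
$$\Delta\Phi=\omega(\hat g^\top\hat\alpha)(\hat\beta^\top\hat h^{\rm new}),\qquad M(h^{\rm new}-h)=\omega\alpha_e(\hat\beta^\top\hat h^{\rm new}).$$
Solving for $\hat\beta^\top\hat h^{\rm new}$ gives
$$\Delta\Phi=\frac{\Xi}{1-\omega\beta_{e'}^\top M^{-1}\alpha_e},\qquad \Xi=\omega(g_z-g_e)(h_z-h_{e'}).$$
Set $\Xi=0$ for a step without a splice. By (8) and Lemma 2(b), the denominator is $1+O(\tau^4)$. By (3) and (9), $\mathbb E\,\Xi=0$.

We have $\|\nu\|_1\le1$, and every $e\in\mathcal S_u$ has $\ell_e\ge1/\sigma_u$. So Lemma 2(b), (4) and (8) give
$$|\Xi|\le f_e|g_z-g_e|\le f_e\|M^{-1}\alpha_e\|_\infty+\eta=O(\tau^4).$$

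**The mean of $|\Xi|$.** Let
$$a_z=\sum_{e^+=z}f_e|g_e-g_z|,\qquad b_z=\frac1{d_z}\sum_{e^-=z}f_e|h_e-h_z|.$$
By (3), $N\,\mathbb E|\Xi|=\sum_za_zb_z$. Vertices with $g_z=0$ have $a_z=0$ and can be ignored.

First, by Cauchy–Schwarz and (9),
$$\sum_zd_zg_zb_z^2\le\sum_{e^-\in V}f_eg_eh_{e^+}^2-\sum_zd_zg_zh_z^2\le g^\top c\le1.\tag{10}$$
The middle step holds because, by (9), the edges into $z\in V$ contribute at most $d_zg_zh_z^2$ to the first sum.

Second, let $\psi(t)=t\ln(\sigma_ut)$, with $\psi(0)=0$. Pinsker's inequality for the distributions $f_eg_e/(d_zg_z)$ and $f_e/d_z$ on the in-edges of $z$ gives
$$\frac{a_z^2}{2d_zg_z}\le\sum_{e^+=z}f_eg_e\ln\frac{g_e}{g_z}=\sum_{e^+=z}f_e\psi(g_e)-d_z\psi(g_z).$$
Let $k=M\mathbf 1$, so $k_z$ is the weight of the out-edges of $z$ that are marked or end at the root. We have $\psi(g_e)=0$ on marked edges and on edges leaving the root. So the sum over $z$ telescopes:
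$$\sum_z\frac{a_z^2}{2d_zg_z}\le-\sum_zk_z\psi(g_z)\le\sum_zk_z\big(\lambda g_z+e^{-\lambda}\big)\le\lambda+1.\tag{11}$$
Here we used $\sigma_u\ge1$, the inequality $t\ln(1/t)\le\lambda t+e^{-\lambda}$, and the bounds $g^\top k=\nu^\top\mathbf 1\le1$ and $\sum k_z\le2^\lambda$.

By (10), (11) and Cauchy–Schwarz, $\mathbb E|\Xi|\le\lambda/N$.

**Conclusion.** Each step changes $\Phi$ by $O(\tau^4)$. Both the conditional mean and the conditional second moment of the change are $O(\tau^4\lambda/N)$. Over $TN$ steps, each sums to $O(\lambda^{-10})$. By Fact B, $\Phi$ moves by at most $0.04$, except with probability $e^{-\Omega(\lambda^{10})}$. Combine this with Lemma 4 and a union bound over $u$. ∎

### 3.4 A normwise solver

**Lemma 6.** Take $A=\emptyset$, and suppose all phases are good. For any $b$ and $q$, we can compute $M_0^{-1}b$ and $M_0^{-\top}b$ with $\ell_\infty$ error at most $2^{-q}\|b\|_\infty$, in $m\,\mathrm{poly}(\lambda,q)$ bit operations.

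*Proof.* Goodness is invariant under transposition, so it suffices to treat $M_0$.

The last matrix is easy to invert. By (7) and $D_J\preceq I$, we have $U_J\succeq D_J/(5T)^2$. For $\bar M=D_J^{-1/2}M_JD_J^{-1/2}$, Lemma 2(a) gives
$$\|(I-\bar M/2)x\|_2^2\le\|x\|_2^2-\tfrac12x^\top\bar Mx\le(1-\Omega(T^{-2}))\|x\|_2^2.$$
So a Neumann series applies $M_J^{-1}$, with $O(T^2)$ terms per bit of accuracy.

We keep the residual as a sum $b_0+\dots+b_J$, starting from $b_0=b$ and $b_j=0$ for $j>0$. Its *size* is $\varrho=\sum_j\|b_j\|_{U_j^{-1}}$. One cycle computes
$$r_0=b_0,\quad r_{j+1}=Y_jr_j+b_{j+1},\qquad x_J=M_J^{-1}r_J,\quad x_j=\tau D_j^{-1}r_j+X_jx_{j+1},$$
and adds $x_0$ to the solution. These definitions give
$$r_j-M_jx_j=(r_{j+1}-M_{j+1}x_{j+1})-b_{j+1}+E_jx_{j+1}.$$
Summing over $j$ yields $\sum_jb_j-M_0x_0=\sum_{j<J}E_jx_{j+1}$. So the new residual is represented by $b_j'=E_jx_{j+1}$ for $j<J$, and $b_J'=0$.

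By (6), $\|r_j\|_{U_j^{-1}}\le2\varrho$. Since $U_j\preceq2D_j$, we get $\|D_j^{-1}r_j\|_{U_j}\le4\varrho$. Lemma 2(b) and (6) then give $\|x_j\|_{U_j}=O(T\varrho)$. By (G2), the new size is
$$O(J\tau^2T\varrho)=O(\varrho/\lambda)\le\varrho/2.$$
Since $U_0\succeq I/2$ and $U_j\preceq2^{\lambda+1}I$, it suffices to run $O(q+\lambda)$ cycles.

The whole computation is a sequence of $\mathrm{poly}(\lambda,q)$ linear maps, each of norm $2^{O(\lambda)}$. So errors are amplified by at most $2^{\mathrm{poly}(\lambda,q)}$. After scaling $b$ to norm about $1$, fixed-point arithmetic with $\mathrm{poly}(\lambda,q)$ bits is enough. ∎

## 4. Tools for walks of bounded lifetime

From now on, an *operation* is an arithmetic operation or a comparison on floats with polylogarithmically many mantissa bits. Exponents are bounded in §7. Outside Proposition 7, we only add, multiply, divide and compare nonnegative numbers. Rounding errors are therefore relative, and polylogarithmic precision makes them as small as we need. Matrix entries need only be known to that relative precision.

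In §4 and §5, $P$ is a substochastic matrix on a set $V$ of $n$ states. It has at most $m$ nonzero entries, where $m\ge n$, and its lifetime is at most a known number $K$. We write $G=(I-P)^{-1}$.

**Proposition 7.** Each of the following takes $m\log^{O(1)}(nK/(\xi\delta))$ operations.

(a) Given $b$, compute $Gb$ with $\ell_\infty$ error at most $\xi\|b\|_\infty$, with probability $1-\delta$.

(b) Compute $\pi\ge\mathbf 1$ with $\pi^\top P\le\pi^\top$ and $\|\pi\|_1\le4n^2K$, with probability $1-\delta$.

(c) Build a random monotone map $\mathsf H$ on subsets of $V$ such that, for each fixed $A$, with probability $1-\delta$,
$$\{u:\mathrm{hit}(u,A)\ge0.4\}\subseteq\mathsf H(A)\subseteq\{u:\mathrm{hit}(u,A)\ge0.2\}.\tag{12}$$

(d) Maintain $\mathsf H(A)$ through any sequence of insertions into $A$.

*Proof.* Round $P$ down to a matrix $Q$ whose entries are multiples of $2^{-q}$, where $q$ is a large constant times $\log(nK/(\xi\delta))$. This changes $G$ (in $\|\cdot\|_\infty$) and all hitting probabilities by $O(nK^22^{-q})$.

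We use the homotopy of [CKP16, AJSS]. Let $t$ run through $1,\frac12,\frac14,\dots$ until $t\le1/(2K)$, and then take $t=0$. Put $Q_t=(1-t)Q$ and $G_t=(I-Q_t)^{-1}$, so that $\|G_t\|_\infty\le\min(K,1/t)$. For each $t$ we find an integer vector $\pi$ with
$$\pi\ge\mathbf 1,\qquad \sigma^\top:=\pi^\top(I-Q_t)\ge\mathbf 1^\top,\qquad\|\pi\|_1\le4n^2K.\tag{13}$$
For $t=1$, take $\pi=\mathbf 1$.

Given such a $\pi$, form a network with weight $\pi_u(Q_t)_{uv}$ on $u\to v$, weight $\sigma_v$ on $0\to v$, and weight $\pi_u(1-(Q_t\mathbf 1)_u)$ on $u\to0$. Its random walk is $Q_t$, and $M_0=\operatorname{diag}(\pi)(I-Q_t)$. It meets the conditions of §3 with $\lambda=O(q)$. So Lemmas 4 and 6 let us apply $G_t$ and $G_t^\top$ to high accuracy.

For the next value $t'$,
$$G_{t'}=\sum_{i\ge0}\big((t-t')G_tQ\big)^iG_t,\qquad \|(t-t')G_tQ\|_\infty\le\tfrac12.$$
Hence we can compute an integer vector within $1$ of $(n+2)G_{t'}^\top\mathbf 1$ in each coordinate. This vector satisfies (13) for $t'$.

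At $t=0$ we obtain (a). We also obtain (b), because the slack $\sigma\ge\mathbf 1$ absorbs $\pi^\top(P-Q)$. For (c), let $\mathsf H(A)=\{u:\mathrm{est}(u,A)\ge0.3\}$ and apply Lemma 5.

For (d), recall that the walks are stored as a directed acyclic graph of $m\,\mathrm{poly}(\lambda)$ concatenation nodes. When $v$ joins $A$, mark the initial edges into $v$. Propagate each new mark to the nodes that point to it, and update the totals $\mathrm{est}(u,A)$. Each node is marked at most once. ∎

## 5. Entrywise solving for bounded lifetime

**Proposition 8.** Given $b\ge0$, with probability $1-\delta$ we can compute vectors $\approx_\varepsilon Gb$ and $\approx_\varepsilon G^\top b$ in $m\log^{O(1)}(nK/(\varepsilon\delta))$ operations.

The entries of $P$, $b$ and $Gb$ may be arbitrarily small.

*Proof.* It suffices to treat $Gb$. Indeed, take $\pi$ from Proposition 7(b) and let $\Pi=\operatorname{diag}(\pi)$. Then $\Pi^{-1}P^\top\Pi$ is substochastic. Its Green matrix is $\Pi^{-1}G^\top\Pi$, so its lifetime is at most $4n^2K^2$.

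Let $x=Gb$, so that $x=b+Px$. Assume $\varepsilon\le1/10$, and set
$$\gamma=\frac1{100(n+1)K},\quad \xi=\frac\varepsilon{100n},\quad r=\Big\lceil\log_2\frac{4K^2}\xi\Big\rceil,\quad \zeta=\gamma2^{-r}.$$

**Level sets.** For $\theta>0$, define $V_\theta=\{v:x_v\ge\theta\}$ and
$$V_\theta^+=V_\theta\cup\{v:b_v\ge\gamma\theta\}\cup\{v:P_{vw}x_w\ge\gamma\theta\text{ for some }w\in V_\theta\}.$$
Both families are nested, so together they contain at most $2n+2$ distinct sets. These sets depend only on the input. We build one map $\mathsf H$ and may assume that (12) holds for all of them. For the adaptively chosen sets below, we use only the monotonicity of $\mathsf H$.

We claim that
$$V_{\theta/2}\subseteq\mathsf H(V_\theta^+),\qquad \mathsf H(V_\theta)\subseteq V_{\theta/5}.\tag{14}$$
Since $x\ge Px$, we have $x_u\ge\theta\,\mathrm{hit}(u,V_\theta)$. This gives the second inclusion.

For the first, let $\bar x=\min(x,\theta)$. Outside $V_\theta^+$ we have $\bar x\le P\bar x+(n+1)\gamma\theta$. Running the walk until it hits $V_\theta^+$ gives
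$$\bar x_u\le\theta\,\mathrm{hit}(u,V_\theta^+)+K(n+1)\gamma\theta.$$
So $x_u\ge\theta/2$ implies $\mathrm{hit}(u,V_\theta^+)\ge0.49$.

**The algorithm.** Fix a set of *heavy* pairs $(v,w)$ that contains all pairs with $P_{vw}\ge\zeta$ and none with $P_{vw}<\zeta/2$. Let $\mathsf N(A)$ consist of $A$ and all $v$ such that $(v,w)$ is heavy for some $w\in A$.

We maintain a set $S$ of *settled* vertices, with values $\tilde x_w$. For $v\notin S$ we maintain $\tilde c_v=b_v+\sum_{w\in S}P_{vw}\tilde x_w$. We also maintain a growing set $A_0\supseteq S$ and the sets
$$A_{i+1}=A_i\cup\mathsf H(\mathsf N(A_i)),\qquad 0\le i<r.$$
Initially $S=A_0=\emptyset$. While $S\ne V$, perform the following round.

1. Let $\mu=\max_{v\notin S}\tilde c_v$. If $\mu=0$, set all remaining values to $0$ and stop. Otherwise put $\theta_i=4K\mu\,2^{-i}$.
2. Add to $A_0$ every $v\notin S$ with $\tilde c_v\ge\gamma\theta_r/2$, and update the sets $A_i$.
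3. Let $W=A_r\setminus S$. Use Proposition 7(a), with fresh randomness, to compute a vector $y$ within $\xi\mu$ of $(I-P_{WW})^{-1}\tilde c_W$.
4. For each $v\in W$ with $y_v\ge\mu/8$, set $\tilde x_v=y_v$ and add $v$ to $S$ and to $A_0$.

**Correctness.** We show by induction that every round settles a vertex, and that $\tilde x_S\approx_{k\varepsilon/n}x_S$ after $k$ rounds.

Suppose this holds after $k<n$ rounds. Let $c_v=b_v+\sum_{w\in S}P_{vw}x_w$. Allowing for rounding, $\tilde c\approx_ac$ with $a=(k+\frac12)\varepsilon/n$. On $\bar S=V\setminus S$ we have $x_{\bar S}=(I-P_{\bar S\bar S})^{-1}c$. Hence $x^*=\max_{v\notin S}x_v$ satisfies
$$\mu/2\le x^*\le2K\mu.$$
In particular, stopping when $\mu=0$ is correct.

We claim that $V_{\theta_i}\subseteq A_i$ after step 2. For $i=0$ this holds because $\theta_0>x^*$. Assume it for some $i<r$, and let $v\in V_{\theta_i}^+\setminus(S\cup V_{\theta_i})$. There are two cases.

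- If $b_v\ge\gamma\theta_i$, or if the vertex $w$ witnessing $v\in V_{\theta_i}^+$ is settled, then $c_v\ge\gamma\theta_i$. So $v\in A_0$.
- Otherwise $w\in V_{\theta_i}\subseteq A_i$ and $x_w\le\theta_0$. So $P_{vw}\ge\gamma\theta_i/\theta_0\ge\zeta$.

Thus $V_{\theta_i}^+\subseteq\mathsf N(A_i)$. Monotonicity and (14) give $V_{\theta_{i+1}}\subseteq A_{i+1}$, which proves the claim.

All coordinates of $x$ outside $A_r$ are therefore below $\theta_r$. Dropping them lowers the solution on $W$ by at most $K\theta_r\le\xi\mu$. Consequently
$$e^{-a}x_v-2\xi\mu\le y_v\le e^ax_v+\xi\mu\qquad(v\in W).$$
If $y_v\ge\mu/8$, this gives $y_v\approx_{a+16\xi}x_v$, and $a+16\xi\le(k+1)\varepsilon/n$.

Every unsettled $v$ with $x_v\ge\mu/4$ lies in $W$ and gets settled. So the round settles at least one vertex, and $x^*$ falls by a factor of at least $2$.

**Running time.** A vertex added to $A_0$ in step 2 has $x_v\ge c_v\ge\zeta x^*/2$. A vertex added in step 4 has $x_v\ge\mu/16\ge\zeta x^*$. Since $x^*$ only decreases, $A_0\subseteq V_{\zeta x^*/10}$ in every round.

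If $A_i\subseteq V_\theta$, then $\mathsf N(A_i)\subseteq V_{\zeta\theta/2}$, and so $A_{i+1}\subseteq V_{\zeta\theta/10}$ by (14). Hence every $v\in W$ has
$$x_v\ge(\zeta/10)^{r+1}x^*=2^{-O(r^2)}x^*.$$
Since $x^*$ halves in each round, a vertex belongs to $W$ in only $O(r^2)$ rounds. The systems in step 3 thus have total size $O(mr^2)$. We give each of the at most $n$ solver calls failure probability $\delta/(4n)$.

The sets $A_i$ only grow, so $r$ copies of the data structure in Proposition 7(d) maintain them. Each entry of $P$ is added into $\tilde c$ at most once. Steps 1 and 2 are implemented with priority queues. ∎

## 6. Removing the dependence on the lifetime

Now let $P$ be an irreducible stochastic matrix with zero diagonal on a set $V$, where $2\le|V|\le n$. Let $\phi$ be a stationary measure of $P$. The *stationary flow* is $f_{uv}=\phi_uP_{uv}$. Write $f(S)$ for the flow leaving $S$, which equals the flow entering $S$.

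Call a nonempty set $R\subseteq V$ a *$\Gamma$-anchor set* if
$$\phi_v\le\Gamma f(S)\quad\text{whenever }v\in S\subseteq V\setminus R.$$
The set $V$ is trivially a $1$-anchor set. We will shrink $R$ to a single vertex while $\log\Gamma$ stays polylogarithmic. Write $\bar R=V\setminus R$ and $G=(I-P_{\bar R\bar R})^{-1}$.

**Lemma 9.** If $R$ is a $\Gamma$-anchor set, then $P_{\bar R\bar R}$ has lifetime at most $K:=2n^4\Gamma$.

*Proof.* Let $v\in\bar R$. Let $S$ be the set reachable from $v$ along edges of flow at least $\phi_v/(\Gamma n^2)$. Then $f(S)<\phi_v/\Gamma$, so $S$ meets $R$.

Merge $R$ into a root. This gives a network with $M=\operatorname{diag}(\phi_{\bar R})(I-P_{\bar R\bar R})$. A path of the above edges shows that the resistance from $v$ to the root is at most $2n^3\Gamma/\phi_v$. By Lemma 2(b),
$$G_{uv}\le G_{vv}=\phi_v(M^{-1})_{vv}\le2n^3\Gamma.$$
Summing over $v$ proves the lemma. ∎

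**Lemma 10.** Let $R$ be a $\Gamma$-anchor set with $|R|\ge2$. Let $\xi\le1/(10n)$, $k=\lceil\log_2n\rceil$ and $\Theta=100n^2K/\xi$. Using $O(k)$ calls to Proposition 8 and $O(mk)$ further operations, we can compute the following.

1. A partition of $V$ into at least two *clusters*, each with a representative, and numbers $\rho_v\approx_{2\xi}\phi_v/\phi_{\mathrm{rep}(v)}$ for all $v$.
2. A nonempty set $R'$ of representatives with $|R'|\le(1-\frac1{2k})|R|$.

Moreover, $f(C)\le6n\Theta f(S)$ whenever $S$ is a union of clusters disjoint from $R'$ and $C\subseteq S$ is a cluster.

*Proof.* An *excursion* from $r\in R$ runs the chain until the first positive time at which it is in $R$. For $Z\subseteq R$ and $v\in\bar R$, define:

- $p(r,Z)$, the probability that the excursion ends in $Z$;
- $q_r=p(r,R\setminus\{r\})>0$;
- $N_r(v)$, the expected number of visits of the excursion to $v$;
- $h_Z(v)$, the probability that the chain started at $v$ first enters $R$ in $Z$.

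We use the standard excursion decomposition of a stationary chain. The restriction of $\phi$ to $R$ is stationary for $p$, and $\phi_v=\sum_r\phi_rN_r(v)$. Likewise, $f_{uv}$ is the sum over $r$ of $\phi_r$ times the expected number of traversals of $u\to v$ in an excursion from $r$.

By Lemma 9, $N_r(v)$ is at most $K$ times the probability that the excursion visits $v$. The Markov property then gives
$$N_r(v)\,h_Z(v)\le K\,p(r,Z).\tag{15}$$

**Choosing $R'$.** Give the vertices of $R$ distinct $k$-bit labels. Consider the $2k$ subsets $Z\subseteq R$ defined by fixing one bit. For each, compute $h_Z=GP_{\bar RZ}\mathbf 1$, and from it all the values $p(r,Z)$, to relative error $\xi$.

For each $r$, consider the $k$ of these sets that do not contain $r$. Let $Z(r)$ be the one with the largest estimate of $p(r,Z)$, and let $a_r$ be that estimate. These $k$ sets cover $R\setminus\{r\}$, so
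$$a_r\le2p(r,Z(r)),\qquad q_r\le2na_r.\tag{16}$$
Some set $Z^*$ equals $Z(r)$ for at least $|R|/(2k)$ vertices $r$. Remove those vertices from $R$ to obtain $R'$. Then $R'\supseteq Z^*\ne\emptyset$.

**Choosing the clusters.** One transposed solve gives $\tilde y\approx_\xi y$, where
$$y_v=\sum_{r\in R}N_r(v)/a_r\qquad(v\in\bar R).$$
Call $v$ *deep* if $\tilde y_v\ge\Theta$. By (15) with $Z=R\setminus\{r\}$, and by (16),
$$h_{\{r\}}(v)\le0.9\quad\Longrightarrow\quad N_r(v)\le20nKa_r.\tag{17}$$
All such $r$ together contribute at most $20n^2K$ to $y_v$. If $v$ is deep, then $y_v\ge\Theta/2$, so this contribution is at most $0.4\,\xi y_v$.

Hence each deep $v$ has an *owner* $r$ with $h_{\{r\}}(v)>0.9$, which is necessarily unique. We read off its label, bit by bit, from the estimates of $h_Z(v)$.

For $r\in R$, the cluster $C_r$ consists of its representative $r$ and the deep vertices that $r$ owns. Every other vertex forms a cluster by itself.

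**The ratios.** Let $v$ be deep with owner $r$. We have just shown that $N_r(v)$ lies between $(1-0.4\xi)a_ry_v$ and $a_ry_v$. By (15), stationarity and (16),
$$\sum_{r'\ne r}\phi_{r'}N_{r'}(v)\le2K\sum_{r'\ne r}\phi_{r'}\,p(r',\{r\})=2K\phi_rq_r\le4nK\phi_ra_r\le\xi\,\phi_ra_ry_v.$$
This holds whatever the unknown values $\phi_{r'}$ are. It follows that
$$\phi_v\approx_\xi\phi_ra_ry_v,\qquad\phi_v\le2\phi_rN_r(v).\tag{18}$$
So we take $\rho_v=a_r\tilde y_v$. For representatives we take $\rho_v=1$.

**The cut bound.** Let $S$ be a union of clusters disjoint from $R'$, and let $F=f(S)$.

If $r\in S\cap R$, then $Z(r)=Z^*$ is disjoint from $S$. An excursion from $r$ to $Z^*$ must leave $S$, so $\phi_rp(r,Z^*)\le F$. By (16),
$$\phi_ra_r\le2F\qquad(r\in S\cap R).\tag{19}$$

Next, let $v\in S\setminus R$ be a vertex that is not deep. By (19), excursions that start in $S$ contribute at most $2Fy_v\le4\Theta F$ to $\phi_v$. Excursions that start outside $S$ must enter $S$ before visiting $v$, so they contribute at most $KF$. Hence $\phi_v\le5\Theta F$, which proves the bound for the cluster $\{v\}$.

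Finally, let $C_r\subseteq S$. We bound the flow out of $C_r$ according to its destination.

- The flow to $V\setminus S$ is at most $F$.
- The flow to a vertex $v\in S\setminus R$ that is not deep is at most $\phi_v\le5\Theta F$.
- Let $v\in C_{r'}$ with $r'\ne r$. By (18), the flow from $C_r$ to $v$ is at most $2\phi_r$ times the expected number of arrivals at $v$ in an excursion from $r$. This number is at most $20nKa_r$, by (17) if $v$ is deep and by (16) if $v=r'$. By (19), the flow is at most $80nKF\le\Theta F$.

Summing over destinations gives $f(C_r)\le6n\Theta F$. ∎

## 7. Proof of Theorem 1

**Stationary distributions.** Self-loops do not affect the balance equations, so discard them. A chain with rates $w$ has jump matrix $P_{uv}=w_{uv}/\sum_zw_{uz}$. The two stationary measures are related by $\phi_u=\pi_u\sum_zw_{uz}$, and the two stationary flows coincide. So it suffices to approximate $\phi$ up to scale.

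Set $\xi=\varepsilon/(20n^2)$. We give a recursive procedure that takes $P$ and a $\Gamma$-anchor set $R$. It starts with $R=V$ and $\Gamma=1$.

If $R=\{r\}$, put $\phi_r=1$. Then $\phi_{\bar R}^\top=P_{r\bar R}\,G$, which we compute to relative error $\xi$ by Lemma 9 and Proposition 8.

Otherwise apply Lemma 10. Define rates between distinct clusters by
$$\tilde w(C,C')=\sum_{u\in C,\ v\in C'}\rho_uP_{uv}.$$
This chain is irreducible and has at most $m$ nonzero rates.

If the ratios $\rho_u$ were exact, this chain would have stationary measure $\phi_{\mathrm{rep}(C)}$. Its stationary flow would be $f$ with the clusters contracted. Our rates are $\approx_{3\xi}$ the exact ones, rounding included. By Fact A, $\tilde w$ therefore has a stationary measure
$$\tilde\pi_C\approx_{3n\xi}\phi_{\mathrm{rep}(C)},$$
and its stationary flow is within a factor $2$ of the contracted flow. By the cut bound in Lemma 10, the clusters of $R'$ form a $\Gamma'$-anchor set for its jump matrix, where
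$$\Gamma'=24n\Theta=O(n^7\Gamma/\xi).$$
We compute $\tilde\pi$ recursively, and return $\rho_v\tilde\pi_C$ for each $v\in C$.

Each level shrinks $|R|$ by a factor $1-\frac1{2k}$. So there are $O(\log^2n)$ levels, and also at most $n$. Throughout the recursion,
$$\log K=O\big(\log^2n\cdot\log(n/\varepsilon)\big).$$
There are $O(\log^3n)$ calls to Proposition 8, and we divide the failure probability among them. Each costs $m\log^{O(1)}(n/(\varepsilon\delta))$ operations.

Each level adds at most $5n\xi$ to the error exponent, and the final normalization at most doubles it. The total error is at most $\varepsilon$.

**The system $L^\top y=b$.** Assume $b\ne0$. Build a chain on $V\cup\{0\}$ with rates
$$w_{uv}=-L_{uv},\qquad w_{u0}=(L\mathbf 1)_u,\qquad w_{0v}=b_v.$$
Since $L$ is invertible, every state can reach $0$. So the states reachable from $0$ form an irreducible chain. Extend its stationary measure $\pi$ by zero. The balance equations on $V$ say that $L^\top\pi_V=\pi_0b$. Hence $y=\pi_V/\pi_0$, and part 1 applies.

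**The system $Lx=b$.** Let $\pi=L^{-\top}\mathbf 1>0$ and $\Pi=\operatorname{diag}(\pi)$. The matrix $L^*=L^\top\Pi$ is RDDL, with all row sums equal to $1$. Moreover
$$x=(L^*)^{-\top}\Pi b.$$
Compute $\pi$ to relative error $\varepsilon/(10n)$. This gives all rates of the chain associated with $L^*$ and $\Pi b$ to the same relative error. By Fact A, a second application of part 1 yields $\tilde x\approx_\varepsilon x$.

**Bit complexity.** By Fact A, input mantissas may be truncated to polylogarithmic length. By the tree theorem, the nonzero normalized stationary flows have logarithms of magnitude at most $2^B\mathrm{poly}(n)$. The flows at every level of the recursion are within a constant factor of sums of these.

A nonzero entry of any Green matrix we use lies between a product of at most $n$ transition probabilities and the lifetime bound. It follows that all exponents have $O(B+\log(n/(\varepsilon\delta)))$ bits. Exponents are only added, subtracted and compared. So each operation costs $B\log^{O(1)}(n/(\varepsilon\delta))$ bit operations. We halt any run that exceeds the stated time bound, which can happen only on a failure event. ∎
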